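\documentclass[pra,amssymb,amsfonts,amsmath]{revtex4}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bk}[2]{\langle #1|#2\rangle}
\newcommand{\pr}[1]{|#1\rangle\!\langle #1|}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Fs}{F_{\mathrm{sep}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\boldsymbol}

\begin{document}

\title{Universal nonlinear entanglement witnesses of size-independent accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct observables on several copies of a state which measure its
geometric entanglement in arbitrary systems of distinguishable particles,
bosons and fermions. For a pure state and accuracy $\eps$,
$O(\eps^{-2}\log(1/\eps))$ copies suffice, whatever the number of particles
and their dimensions. This is optimal up to the logarithm. The best earlier
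size-independent bound was exponential in a power of $1/\eps$ and covered
only distinguishable particles. For mixed states of rank $r$ we measure the
convex roof with a number of copies polynomial in $r/\eps$. Both results rest
on a sharp inequality for the projection onto the highest-weight component of
$k$ copies.
\end{abstract}

\maketitle

\section{Introduction}

Entanglement is not a linear function of the state, and an observable which
recognizes all entangled pure states has to act on more than one copy of the
system. Kotowski, Kotowski and Ku\'s \cite{kkk} built such a two-copy
observable for distinguishable particles, bosons and fermions in a uniform
way, combining the generalized concurrence of \cite{mkb} with Lichtenstein's
description of highest-weight orbits \cite{licht}. Its expectation value
vanishes precisely on nonentangled pure states. For mixed states it gives
lower bounds on a convex roof, which may vanish on entangled states. The
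construction was developed further in \cite{ok,osz}.

One would like such a witness to tell also how entangled the state is, at a
cost which does not grow with the system. A natural quantity to ask for is
the largest fidelity $F$ with a nonentangled pure state, $1-F$ being the
geometric measure of entanglement \cite{wg}. For distinguishable particles
the two-copy witness is the product test. Its signal is of the order of $1-F$
in systems of any size \cite{hm,sw}, and its exact worst case is known
\cite{bjw}. Size-independent tests for Slater determinants and Gaussian states
were established recently \cite{iyer,rad,west,briet}. The tolerant versions
in \cite{iyer,rad} separate only restricted pairs of values of $F$. For
distinguishable particles there are multi-copy hierarchies converging to $F$
\cite{wein}, and Bao, Helsen and Nguyen \cite{bhn} proved that $F$ can be
found to accuracy $\eps$ from $2^{\widetilde O(\eps^{-5})}$ copies, regardless
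of the size of the system. To our knowledge this is the best size-independent
bound so far, and none was available for fermions. For bipartite mixed states
complete multi-copy criteria exist \cite{fraser}, but we know of no estimate
of a multipartite convex roof whose cost is independent of the dimensions.

Below we treat all systems considered in \cite{kkk}, together with fermionic
Gaussian states. We first bound the $k$-copy version of the witness in terms
of $F$, with constants which cannot be improved for any $k$
[Eq.~(\ref{main})]. We then give an observable whose single outcome is within
$\eps$ of $F$ with probability $1-\delta$, and which acts on
$O(\eps^{-2}\log(1/\eps\delta))$ copies [Eq.~(\ref{n1})]. Finally, we measure
the convex roof of the geometric measure at a cost which depends on the state
only through its rank [Eq.~(\ref{n2})].

\section{Pure nonentangled states}
\label{sec:pure}

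Our systems consist of any finite number of constituents of the following
kinds.
\begin{enumerate}
\item $q$ bosons, with the space $\vee^q\mathbb{C}^N$, $N\ge2$, and the group
    $SU(N)$. The nonentangled vectors are $\ket\phi^{\otimes q}$. For $q=1$
    this is one distinguishable particle.
\item $q$ fermions, with the space $\wedge^q\mathbb{C}^N$, $1<q<N$, and the
    group $SU(N)$. The nonentangled vectors are the Slater determinants.
\item The even part of the Fock space of $N\ge4$ fermionic modes, with the
    group $Spin(2N)$. The nonentangled vectors are the Gaussian ones.
\end{enumerate}
Let $\cH$ be the tensor product of the spaces of the constituents and $K$ the
product of their groups. Let $\cX$ be the set of unit vectors which are
products of nonentangled vectors. Then $\cH$ is irreducible under $K$, and
$\cX$ is, up to phases, the orbit of the vector of highest weight
$\bs\lambda$ \cite{kkk,osz}. The only feature of the system which will enter
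our bounds is the number
\begin{equation}\label{kappa}
\kappa=\begin{cases}
0&\text{if all constituents are of the first kind},\\
1&\text{if the second kind occurs, but not the third},\\
2&\text{if the third kind occurs}.
\end{cases}
\end{equation}
We abbreviate $\nu=1+\kappa$. For a density matrix $\rho$, and for a vector
$\psi$ of any length, put
\begin{equation}
F(\rho)=\max_{x\in\cX}\bra x\rho\ket x,\qquad
F(\psi)=\max_{x\in\cX}|\bk{x}{\psi}|^2 .
\end{equation}

Denote by $\cH_k$ the span of the vectors $\ket x^{\otimes k}$, $x\in\cX$, by
$d_k$ its dimension and by $P_k$ the projection onto it. In particular
$\cH_0=\mathbb{C}$ and $\cH_1=\cH$. The space $\cH_k$ consists of symmetric
tensors, is contained in $\cH_{k-1}\otimes\cH$, and is the tensor product of
the corresponding spaces of the constituents. It is irreducible with highest
weight $k\bs\lambda$, so by Schur's lemma
\begin{equation}\label{schur}
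P_k=d_k\int_\cX \pr{x}^{\otimes k}\,dx ,
\end{equation}
where $dx$ is the invariant probability measure. By Weyl's formula $d_k$ is a
polynomial in $k$, hence $d_k/d_{k-1}\to1$.

We shall study the expectation values
\begin{equation}
Z_k(\rho)=\tr\big(P_k\rho^{\otimes k}\big),\qquad
Z_k(\psi)=\big\|P_k\ket\psi^{\otimes k}\big\|^2 .
\end{equation}
Since $P_k\ge\pr x^{\otimes k}$ for all $x\in\cX$, we have $Z_k\ge F^k$. The
witness of \cite{kkk} is a positive operator $A$ on $\cH\otimes\cH$ with
kernel $\cH_2$. Replacing it by a projection, as is done in \cite{kkk,ok},
one obtains the generalized concurrence $c(\psi)=\sqrt{1-Z_2(\psi)}$ of a
unit vector.

\section{Action of the swap on highest-weight spaces}
\label{sec:swap}

Let $S$ exchange the last of $k+1$ copies with one of the first $k$. Consider
its compression to $\cH_k\otimes\cH$,
\begin{equation}
T_k=(P_k\otimes I)\,S\,(P_k\otimes I),
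\end{equation}
which does not depend on the copy chosen. It is the identity on $\cH_{k+1}$.
In the Appendix we show that, for a single constituent, the eigenvalues of
$T_k$ on the orthogonal complement of $\cH_{k+1}$ lie in $[-1/k,\beta_k]$,
where
\begin{equation}\label{beta}
\beta_k=\frac{1+\kappa}{k(k+\kappa)} .
\end{equation}
Note that $1/k^2\le\beta_k\le1$ and that $\beta_k$ does not decrease with
$\kappa$.

For a composite system $T_k$ is the tensor product of the operators of the
constituents. An eigenvalue on the complement of $\cH_{k+1}$ is thus a
product of numbers from $\{1\}\cup[-1/k,\beta_k]$, at least one of which
comes from the interval. If the product is positive, it contains either a
factor from $(0,\beta_k]$ or two negative factors, and in both cases it is at
most $\beta_k$. For all our systems, therefore,
\begin{equation}\label{T}
T_k\le P_{k+1}+\beta_k(I-P_{k+1})\qquad\text{on }\cH_k\otimes\cH .
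\end{equation}
Although $T_k$ has negative eigenvalues of order $1/k$, the positive ones on
the complement are of order $1/k^2$ and can be summed over $k$. We now
exploit this.

Fix a unit vector $\psi$ and write $F=F(\psi)$. The map
$\Phi\mapsto P_k(\Phi\otimes\psi)$ from $\cH_{k-1}$ to $\cH_k$ has the
adjoint $\Xi\mapsto(I\otimes\bra\psi)\Xi$. Their common squared norm is
\begin{equation}\label{h}
h_k=\max_{\Phi\in\cH_{k-1}}\|P_k(\Phi\otimes\psi)\|^2
=\max_{\Xi\in\cH_k}\bra\Xi\big(I\otimes\pr\psi\big)\ket\Xi ,
\end{equation}
with both maxima taken over unit vectors. From (\ref{schur}),
\begin{equation}\label{hlim}
\|P_k(\Phi\otimes\psi)\|^2
=d_k\int|\bk{x^{\otimes(k-1)}}{\Phi}|^2\,|\bk x\psi|^2dx
\le\frac{d_k}{d_{k-1}}F,
\end{equation}
so $\limsup_k h_k\le F$. Now let $\Xi$ attain the second maximum in
(\ref{h}). Then
$h_k=\bra{\Xi\otimes\psi}S\ket{\Xi\otimes\psi}
=\bra{\Xi\otimes\psi}T_k\ket{\Xi\otimes\psi}$, while
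$\|P_{k+1}(\Xi\otimes\psi)\|^2\le h_{k+1}$. Inequality (\ref{T}) gives
\begin{equation}
1-h_k\ge(1-\beta_k)(1-h_{k+1})
=\frac{(k-1)(k+1+\kappa)}{k(k+\kappa)}\,(1-h_{k+1}).
\end{equation}
On iteration the factors telescope, and for every $M\ge k$
\begin{equation}
1-h_k\ge\frac{k-1}{k+\kappa}\,\frac{M+1+\kappa}{M}\,(1-h_{M+1}).
\end{equation}
Letting $M\to\infty$ we find
\begin{equation}\label{hk}
h_k\le F+\frac{1+\kappa}{k+\kappa}\,(1-F).
\end{equation}
The dimensions $d_k$ served only to identify the limit and have disappeared.
Moreover
$P_k\ket\psi^{\otimes k}=P_k\big(P_{k-1}\ket\psi^{\otimes(k-1)}\otimes\ket\psi\big)$,
hence $Z_k(\psi)\le h_kZ_{k-1}(\psi)$.

To pass to a density matrix $\rho$, purify it by adding one distinguishable
particle. This does not change $\kappa$, and the purification $\psi$ has
$F(\psi)=F(\rho)$. The vector $(P_k\otimes I)\ket\psi^{\otimes k}$ is
invariant under permutations of whole copies and under permutations of the
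factors $\cH$ alone. It is thus already symmetric in the added particles,
which means that $Z_k(\psi)=Z_k(\rho)$. We have proved the following.
\emph{For every system of Section~\ref{sec:pure}, every state $\rho$ and
every $k\ge1$, with $F=F(\rho)$,}
\begin{equation}\label{main}
F^k\le Z_k(\rho)\le\prod_{l=1}^k
\Big(F+\frac{1+\kappa}{l+\kappa}\,(1-F)\Big).
\end{equation}
The $l$-th factor is at most $F+\nu/l$, so the inequality between arithmetic
and geometric means yields
\begin{equation}\label{rate}
F\le Z_k(\rho)^{1/k}\le F+\frac{\nu(1+\ln k)}{k}.
\end{equation}
For distinguishable particles, uniform convergence of $Z_k^{1/k}$ was first
shown in \cite{bhn}, by grouping the particles into random blocks. For $k=2$
and a unit vector, (\ref{main}) reads
\begin{equation}\label{conc}
\frac{1-F(\psi)}{2+\kappa}\le c(\psi)^2\le1-F(\psi)^2 .
\end{equation}
For distinguishable particles (\ref{conc}) is contained in the exact result
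of \cite{bjw}. For fermions it gives the best constants, $1/3$ and $1/4$, in
bounds of the type proved in \cite{iyer,rad,west,briet}.

Indeed, the upper bound in (\ref{main}) is attained for all $k$ and each
value of $\kappa$. Take two qubits, two fermions in four modes, or the even
Fock space of four modes. In these cases $K$ acts as $SO(D)$ on
$\mathbb{C}^D$, with $D=4+2\kappa$. The set $\cX$ consists of the unit
vectors with $x\cdot x=0$, and $\cH_k$ of the traceless symmetric tensors. A
real unit vector $\psi$ has $F=1/2$. As a polynomial in $z\in\mathbb{R}^D$,
the tensor $P_k\ket\psi^{\otimes k}$ is harmonic and equals $(\psi\cdot z)^k$
modulo $z\cdot z$. It is therefore
$k!\,|z|^kC_k^{(\nu)}(\psi\cdot z/|z|)/[2^k(\nu)_k]$, where $C_k^{(\nu)}$ is
the Gegenbauer polynomial, $\nu=D/2-1$, and $(\nu)_k$ is the rising
factorial. At $z=\psi$ we get
\begin{equation}\label{quadric}
Z_k(\psi)=\frac{(2\nu)_k}{2^k(\nu)_k},
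\end{equation}
which is the right-hand side of (\ref{main}) for $F=1/2$. For $\kappa=0$
equality also holds for the maximally entangled state in
$\mathbb{C}^N\otimes\mathbb{C}^N$, where $F=1/N$ and
$Z_k=\binom{N+k-1}{k}N^{-k}$.

Formula (\ref{quadric}) is valid for the vector representation of $SO(D)$
with any $D\ge4$, and gives $c(\psi)^2=1/D$ at $F=1/2$. Thus no bound like
(\ref{conc}) can hold with a single constant for all groups.

\section{Measurable entanglement measures}
\label{sec:measures}

According to (\ref{rate}), $F$ is known to accuracy $\eps$ once $Z_t$ is
known for some $t$ of order $\eps^{-1}\log(1/\eps)$. However, $Z_t$ is in
general exponentially small, and estimating it by repeating the projection,
as in \cite{bhn}, takes exponentially many copies. We shall instead average
the projection over all $t$-element subsets of a larger collection of copies,
and take the $t$-th root of the resulting \emph{operator}. The analysis uses
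operator monotonicity, in a way familiar from universal quantum coding
\cite{hayashi}. We present it in the generality needed in the next section.

Let $\omega$ be a state on a finite-dimensional space and $B$ a
permutation-invariant positive operator on $t$ copies. Suppose that for some
vector $z$ with $\|z\|\le1$ and some numbers $f_-,f_+\ge0$,
\begin{equation}\label{hyp}
B\ge\pr z^{\otimes t},\qquad \bra z\omega\ket z=f_-,\qquad
\tr\big(B\omega^{\otimes t}\big)\le f_+^{\,t} .
\end{equation}
On $n$ copies define
\begin{equation}\label{W}
\Theta=\binom nt^{-1}\sum_{|J|=t}B_J,\qquad W=\min\{1,\Theta^{1/t}\},
\end{equation}
where $B_J$ acts on the copies in $J\subset\{1,\dots,n\}$, and the function
is applied to the eigenvalues of $\Theta$. The observable $W$ depends neither
on $\omega$ nor on $z$. We claim that \emph{if $0<\eta<1$ and $n\ge2t/\eta$,
the outcome $w$ of measuring $W$ in the state $\omega^{\otimes n}$ satisfies}
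\begin{equation}\label{tails}
\Pr\big[f_--2\eta\le w\le f_++\eta\big]\ge1-5e^{-t\eta}.
\end{equation}

For the upper tail we may assume $f_++\eta<1$. The mean of $\Theta$ is at
most $f_+^{\,t}$, so by Markov's inequality
\begin{equation}
\Pr[w>f_++\eta]\le\Big(\frac{f_+}{f_++\eta}\Big)^t\le e^{-t\eta}.
\end{equation}

For the lower tail we may assume $f_->2\eta$. Let $M$ be the operator
counting the copies which are in the state $z/\|z\|$. Averaging the first
relation in (\ref{hyp}) over the subsets $J$ gives
\begin{equation}
\Theta\ge\Theta_0:=\|z\|^{2t}\binom Mt\Big/\binom nt .
\end{equation}
In the state $\omega^{\otimes n}$ the observable $\|z\|^2M/n$ is an average
of $n$ independent variables with values in $[0,1]$ and mean $f_-$. By
Hoeffding's inequality it is at least $f_--\eta/2$, except with probability
at most $e^{-n\eta^2/2}\le e^{-t\eta}$. Outside this exceptional event we
have, for $0\le l<t$,
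\begin{equation}
\|z\|^2\,\frac{M-l}{n-l}\ge f_--\frac\eta2-\frac tn\ge f_--\eta,
\end{equation}
and so $\Theta_0\ge(f_--\eta)^t$. The operators $\Theta$ and $\Theta_0$ need
not commute, but inversion reverses the order of positive definite operators.
With $\theta=(f_--2\eta)^t$, the spectral projection of $\Theta$ onto
$[0,\theta]$ is therefore bounded by
$2\theta(\Theta+\theta)^{-1}\le2\theta(\Theta_0+\theta)^{-1}$. Taking
expectation values,
\begin{equation}
\Pr[w<f_--2\eta]\le2e^{-t\eta}+2\Big(\frac{f_--2\eta}{f_--\eta}\Big)^t
\le4e^{-t\eta},
\end{equation}
which completes the proof of (\ref{tails}).

Now let $0<\eps,\delta\le1/2$. Take $\omega=\rho$ and $B=P_t$, and let
$z\in\cX$ attain $F(\rho)$. Choose $\eta=\eps/2$, $n=\lceil4t/\eps\rceil$,
and the least $t$ such that
\begin{equation}
t\ge\frac2\eps\max\big\{\nu(1+\ln t),\ \ln(5/\delta)\big\}.
\end{equation}
By (\ref{rate}), the conditions (\ref{hyp}) hold with $f_-=F(\rho)$ and
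$f_+=F(\rho)+\eps/2$. \emph{Hence, for every system of Section~\ref{sec:pure}
and every pure or mixed state $\rho$, a single measurement of the observable
(\ref{W}) with $B=P_t$ on
\begin{equation}\label{n1}
n=O\Big(\frac1{\eps^2}\log\frac1{\eps\delta}\Big)
\end{equation}
copies returns $F(\rho)$ to within $\eps$ with probability at least
$1-\delta$. The implied constant is absolute.} Since $0\le W\le I$, the
expectation value of $W$ differs from $F(\rho)$ by at most $\eps+\delta$.

The bound (\ref{n1}) is nearly optimal. If $x\in\cX$ and $x'$ is a unit
vector orthogonal to $x$, the state $p\pr x+(1-p)\pr{x'}$ has $F=p$ for
$p\ge1/2$. Estimating $F$ thus includes estimating the bias of a coin, which
for small $\eps$ and $\delta$ requires $\Omega(\eps^{-2}\log(1/\delta))$
samples. Pure states are no easier. The two-qubit states
$\sqrt p\ket{00}+\sqrt{1-p}\ket{11}$ with $p=3/4\pm2\eps$ have $F=p$ and
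overlap $1-O(\eps^2)$, so Helstrom's bound gives the same estimate. Thus
(\ref{n1}) has the optimal order whenever $\delta\le\eps$, and otherwise
exceeds it by at most a factor of order $\log(1/\eps)$. In the special case
of pure states of two distinguishable particles, $F$ is the largest
eigenvalue of the reduced state, and this factor is known to be unnecessary
\cite{ow}.

\section{Mixed states}
\label{sec:mixed}

A mixed state is nonentangled if it is a convex combination of the
projections $\pr x$, $x\in\cX$. Such a state can have small $F(\rho)$, so the
appropriate quantity is now
\begin{equation}
\Fs(\rho)=\max_\sigma\big\|\sqrt\rho\sqrt\sigma\big\|_1^2 ,
\end{equation}
where $\sigma$ runs over all nonentangled states. The measure $E_G=1-\Fs$
vanishes if and only if $\rho$ is nonentangled. We write $F_m(\rho)$ for the
same maximum restricted to mixtures of at most $m$ pure nonentangled states.

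Let $\rho$ have rank at most $r\le\dim\cH$, and let
$\psi\in\cH\otimes\mathbb{C}^r$ be a purification. For $m\ge r$ its
purifications in $\cH\otimes\mathbb{C}^m$ are
\begin{equation}
\ket{\psi_V}=(I\otimes V)\ket\psi=\sum_{a=1}^m\ket{\psi_a}\otimes\ket a ,
\end{equation}
where $V:\mathbb{C}^r\to\mathbb{C}^m$ is an isometry. They correspond to the
decompositions $\rho=\sum_a\pr{\psi_a}$. A mixture of $m$ pure nonentangled
states is purified by a vector
\begin{equation}\label{y}
\ket y=\sum_{a=1}^m\alpha_a\ket{x_a}\otimes\ket a,\qquad x_a\in\cX,\quad
\sum_a|\alpha_a|^2=1 .
\end{equation}
Uhlmann's theorem \cite{uhl} and the Cauchy--Schwarz inequality give
\begin{equation}\label{roof}
F_m(\rho)=\max_{y,V}|\bk y{\psi_V}|^2=\max_V\sum_aF(\psi_a).
\end{equation}
Since $F_m=\Fs$ for large $m$, we recover the known fact that $E_G$ is the
convex roof of $1-F$ \cite{skb}. Together with (\ref{conc}), and concavity of
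the square root, this bounds the convex roof $c(\rho)$ of the concurrence
studied in \cite{kkk} from both sides,
\begin{equation}\label{croof}
\frac{E_G(\rho)}{\sqrt{2+\kappa}}\le c(\rho)\le\sqrt{2E_G(\rho)} .
\end{equation}

To measure $\Fs$ we first show that short decompositions are enough,
\begin{equation}\label{short}
F_m(\rho)\ge\Fs(\rho)-r/m\qquad(m\ge r).
\end{equation}
The proof is by random sampling, in the manner of Maurey. Let
$\sigma=\sum_jp_j\pr{x_j}$ attain $\Fs$, and put
$\Gamma=\sqrt\rho\,\sigma\sqrt\rho$, so that $\tr\Gamma^{1/2}=\sqrt{\Fs}$.
Let $\Pi$ be the projection onto the range of $\Gamma$, of rank $r'\le r$.
The vectors $\ket{v_j}=\sqrt{p_j}\,\Gamma^{-1/2}\sqrt\rho\ket{x_j}$, with the
inverse taken on the range, satisfy $\sum_j\pr{v_j}=\Pi$. Draw
$j_1,\dots,j_m$ independently with probabilities $\pi_j=\|v_j\|^2/r'$, and
set
\begin{equation}
\hat\sigma=\frac1m\sum_{i=1}^m\frac{p_{j_i}}{\pi_{j_i}}\pr{x_{j_i}},\qquad
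G=\frac1m\sum_{i=1}^m\frac{\pr{v_{j_i}}}{\pi_{j_i}} .
\end{equation}
Then $\sqrt\rho\,\hat\sigma\sqrt\rho=\Gamma^{1/2}G\Gamma^{1/2}$, and
\begin{equation}
\mathbb{E}\tr\hat\sigma\le1,\qquad\mathbb{E}G=\Pi,\qquad
\mathbb{E}G^2=\Big(1+\frac{r'-1}m\Big)\Pi .
\end{equation}
Since $\sqrt g\ge(3g-g^2)/2$ for $g\ge0$,
\begin{equation}
\sqrt{F_m\tr\hat\sigma}\ge\big\|G^{1/2}\Gamma^{1/2}\big\|_1
\ge\tr\big(G^{1/2}\Gamma^{1/2}\big)
\ge\tfrac12\tr\big[(3G-G^2)\Gamma^{1/2}\big].
\end{equation}
Averaging, and using $\mathbb{E}\sqrt{\tr\hat\sigma}\le1$, we obtain
$\sqrt{F_m}\ge(1-r/2m)\sqrt{\Fs}$. This implies (\ref{short}).

Next we construct an operator $B$ satisfying (\ref{hyp}) for
$\omega=\pr\psi$. For a sequence $\mathbf a\in\{1,\dots,m\}^t$, let $t_a$ be
the number of occurrences of the value $a$. Let $P_{\mathbf a}$ be the
product over $a$ of the projections $P_{t_a}$, each acting on the copies at
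which $\mathbf a$ takes the value $a$. Define
\begin{equation}\label{B}
\Lambda=\sum_{\mathbf a}P_{\mathbf a}\otimes\pr{\mathbf a},\qquad
B=\Delta\int(I\otimes V^\dagger)^{\otimes t}\Lambda\,
(I\otimes V)^{\otimes t}dV,\qquad
\Delta=\binom{t+mr-1}{t}\le(t+1)^{mr},
\end{equation}
where $dV$ is the $U(m)$-invariant probability measure on isometries. The
operator $B$ acts on $(\cH\otimes\mathbb{C}^r)^{\otimes t}$ and does not
depend on $\rho$.

The projection $\Lambda$ fixes $\ket y^{\otimes t}$ for every $y$ of the form
(\ref{y}), so $\Lambda\ge\pr y^{\otimes t}$. For any vector $\Xi$ it follows
that $\bra\Xi B\ket\Xi\ge\Delta\int|g(V)|^2dV$, where
$g(V)=\bra{y^{\otimes t}}(I\otimes V)^{\otimes t}\ket\Xi$ is a homogeneous
polynomial of degree $t$ in the $mr$ entries of $V$. Such polynomials form a
$U(m)$-invariant space of functions of dimension at most $\Delta$. The group
acts transitively on the isometries, so the sum of squared moduli of an
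orthonormal basis of this space is constant and equal to its dimension.
Consequently $|g(V_0)|^2\le\Delta\int|g|^2dV$ for every isometry $V_0$.
Choosing $y$ and $V_0$ optimal in (\ref{roof}) and putting
$\ket z=(I\otimes V_0^\dagger)\ket y$, we get
\begin{equation}\label{Blow}
B\ge\pr z^{\otimes t},\qquad\|z\|\le1,\qquad|\bk z\psi|^2=F_m(\rho).
\end{equation}

It remains to bound the expectation value of $B$. Fix $V$ and write
$p_a=\|\psi_a\|^2$ and $f_a=F(\psi_a)$, so that $\sum_ap_a=1$ and
$\sum_af_a\le\Fs$. A product of $s$ distinct positive integers is at least
$s!$, hence (\ref{main}) gives
\begin{equation}
Z_j(\psi_a)\le\prod_{l=1}^j\Big(f_a+\frac{\nu p_a}{l}\Big)
\le\sum_{s=0}^j\binom js f_a^{\,j-s}\frac{(\nu p_a)^s}{s!}.
\end{equation}
Let $\preceq$ denote coefficientwise inequality of power series in $u$. As
$1/s!^2\le4^s/(2s)!$, we have
$\sum_jZ_j(\psi_a)u^j/j!\preceq e^{f_au}\cosh(2\sqrt{\nu p_au})$. The
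addition formula for $\cosh$ and the inequality $\sum_a\sqrt{p_a}\le\sqrt m$
then show that
\begin{equation}
\prod_{a=1}^m\sum_jZ_j(\psi_a)\frac{u^j}{j!}\preceq
e^{\Fs u}\cosh\big(2\sqrt{\nu mu}\big).
\end{equation}
The coefficient of $u^t/t!$ on the left is
$\sum_{\mathbf a}\prod_aZ_{t_a}(\psi_a)$, which is the expectation value of
$\Lambda$ in $\ket{\psi_V}^{\otimes t}$. Therefore
\begin{align}
\bra{\psi_V^{\otimes t}}\Lambda\ket{\psi_V^{\otimes t}}
&\le\sum_{s=0}^t\frac{t!}{(t-s)!\,(2s)!}\,\Fs^{\,t-s}(4\nu m)^s\nonumber\\
&\le\sum_{s=0}^t\binom{2t}{2s}\Fs^{\,t-s}\Big(\frac{4\nu m}t\Big)^s
\le\Big(\sqrt{\Fs}+2\sqrt{\nu m/t}\Big)^{2t}.\label{Bup}
\end{align}
In the second step we used $t^s\,t!/(t-s)!\le(2t)!/(2t-2s)!$. Here the $s$
largest factors on the right are at least $t$, and the remaining ones are at
least $t,t-1,\dots,t-s+1$, respectively.

For $0<\eps,\delta\le1/2$ choose $m=\lceil2r/\eps\rceil$, $\eta=\eps/4$,
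$n=\lceil8t/\eps\rceil$, and the least $t$ such that
\begin{equation}
t\ge\max\Big\{\frac{256\,\nu m}{\eps^2},\ \frac{4mr}\eps\ln(t+1),\
\frac4\eps\ln\frac5\delta\Big\}.
\end{equation}
By (\ref{short}), (\ref{Blow}) and (\ref{Bup}), the conditions (\ref{hyp})
hold with
\begin{equation}
f_-=F_m\ge\Fs-\frac\eps2,\qquad
f_+=e^{\eps/4}\Big(\sqrt{\Fs}+\frac\eps8\Big)^2\le\Fs+\frac{3\eps}4 .
\end{equation}
By (\ref{tails}), measuring the corresponding $W$ on $n$ copies of any
purification of $\rho$ returns $\Fs(\rho)$ to within $\eps$ with probability
at least $1-\delta$.

The purification need not be supplied. Tang, Wright and Zhandry \cite{twz}
constructed a channel $\mathcal{C}$, depending only on $\cH$, $r$ and $n$,
such that for every $\rho$ of rank at most $r$
\begin{equation}
\mathcal{C}(\rho^{\otimes n})=\int_{U(r)}
\big[(I\otimes U)\pr\psi(I\otimes U^\dagger)\big]^{\otimes n}dU ,
\end{equation}
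with $dU$ the Haar measure. Our guarantee holds for each term of this
mixture, so we may apply $\mathcal{C}$ and then measure $W$. \emph{Hence, for
every system of Section~\ref{sec:pure} and every $r$, there is a measurement
on
\begin{equation}\label{n2}
n=O\Big(\frac{r^2}{\eps^3}\log\frac r\eps+\frac r{\eps^4}
+\frac1{\eps^2}\log\frac1\delta\Big)
\end{equation}
copies which, for every state $\rho$ of rank at most $r$, returns the convex
roof $E_G(\rho)$ to within $\eps$ with probability at least $1-\delta$. The
implied constant is absolute.} The Hermitian operator
$I-\mathcal{C}^\dagger(W)$ on $\cH^{\otimes n}$ is the associated nonlinear
witness. Its expectation value is within $\eps+\delta$ of $E_G(\rho)$.

Some dependence on $r$ is unavoidable. Distinguishing separable states on
$\mathbb{C}^N\otimes\mathbb{C}^N$ from states at a small constant trace
distance from them requires $\Omega(N^2)$ copies \cite{bo}. Since $E_G$ is at
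least the square of that distance, and $r\le N^2$, the number of copies must
grow at least linearly with $r$.

\section{Summary and conclusions}

We have turned the universal witness of \cite{kkk} into a measurement of the
amount of entanglement, valid for any combination of distinguishable
particles, bosons and fermions.
\begin{itemize}
\item The $k$-copy witness obeys the sharp inequality (\ref{main}), in which
    the system appears only through $\kappa\in\{0,1,2\}$.
\item The largest fidelity with a nonentangled pure state is obtained from
    $O(\eps^{-2}\log(1/\eps\delta))$ copies. For product states this replaces
    the bound $2^{\widetilde O(\eps^{-5})}\log(1/\delta)$ of \cite{bhn}. For
    Slater determinants and fermionic Gaussian states it gives tolerant tests
    for all pairs of thresholds.
\item For mixed states the convex roof itself is measured, at a cost
    polynomial in the rank and independent of the size of the system. Every
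    entangled state is detected once $\eps<E_G(\rho)/2$ and $r$ is at least
    its rank.
\end{itemize}
We do not know whether the factor $\log(1/\eps)$ in (\ref{n1}) can always be
removed, nor the optimal power of $r$ in (\ref{n2}), which lies between one
and two. Our measurements are collective and our bounds count copies only. A
circuit of size polynomial both in the number of particles and in $1/\eps$ is
not to be expected, since estimating $F$ to inverse polynomial accuracy is
NP-hard \cite{bakshi}.

\section{Appendix}

Here we find the spectrum of $T_k$ for a single constituent. We adapt the
tensor product graph method, known from the theory of $R$-matrices
\cite{mackay,zgb}.

Let $\mathfrak g$ be the complexified Lie algebra of $K$, with the scalar
product normalized so that the roots have squared length $2$. The Casimir
operator takes the value
$C(\bs\mu)=\langle\bs\mu,\bs\mu+2\bs\delta\rangle$ in the representation of
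highest weight $\bs\mu$, where $\bs\delta$ is the half-sum of positive roots.
In the two subsections below we check the following properties for all
$k\ge1$.
\begin{enumerate}
\item $\cH_k\otimes\cH=\cV_0\oplus\dots\oplus\cV_R$, where $\cV_j$ is
    irreducible with highest weight
    $\bs\mu_j=(k+1)\bs\lambda-\bs\gamma_1-\dots-\bs\gamma_j$. The
    $\bs\gamma_i$ are positive roots with nonnegative mutual scalar products.
    In particular $\cV_0=\cH_{k+1}$.
\item There are numbers $\ell>0$ and $\kappa_0\le\kappa$, independent of $k$,
    such that for $0\le j<R$ we have $1+j\kappa_0>0$ and
    \begin{equation}\label{prop2}
    \langle\bs\mu_j+\bs\delta,\bs\gamma_{j+1}\rangle-1=\ell\,(k+1+2j\kappa_0).
    \end{equation}
\end{enumerate}
The $\cV_j$ are inequivalent and $T_k$ commutes with $K$, so $T_k$ acts on
$\cV_j$ as a real number $\tau_j$, with $\tau_0=1$.

Number the copies in $\cH_k$ by $1,\dots,k$ and the additional copy by $0$,
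and let $S$ exchange copies $0$ and $1$. For $X\in\mathfrak g$ let $X_a$ be
its action on copy $a$. The witness of \cite{kkk} is $A=C(2\bs\lambda)I-L$,
where $L$ is the Casimir operator of two copies. The sum
$H=\sum_{a<b}A_{ab}$ over all pairs equals $C((k+1)\bs\lambda)$ minus the
Casimir operator of all copies. It commutes with $S$, and its values $E_j$ on
$\cV_j$ satisfy, by (\ref{prop2}),
\begin{equation}\label{E}
E_0=0,\qquad E_{j+1}-E_j=2\ell\,(k+1+2j\kappa_0).
\end{equation}

The map $X\otimes\Psi\mapsto X_0\Psi$ on $\mathfrak g\otimes\cV_j$ is
equivariant, and the highest weights in $\mathfrak g\otimes\cV_j$ differ from
$\bs\mu_j$ by a root or by zero. A sum of two or more $\bs\gamma_i$ has
squared length at least $4$. Hence
\begin{equation}\label{select}
X_0\cV_j\subset\cV_{j-1}\oplus\cV_j\oplus\cV_{j+1}.
\end{equation}
For each $j<R$ some $X_0$ has a nonzero matrix element from $\cV_j$ to
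$\cV_{j+1}$. Otherwise $\cV_0\oplus\dots\oplus\cV_j$ would be invariant under
$\mathfrak g\oplus\mathfrak g$, which acts irreducibly on $\cH_k\otimes\cH$.
We may take $X$ Hermitian, since such elements span $\mathfrak g$.

Consider first two copies, i.e.\ $k=1$, and let $\Phi\in\cH_2$. The vector
$(X\otimes I+I\otimes X)\Phi$ lies in $\cH_2$ and is annihilated by $A$. The
vector $(X\otimes I-I\otimes X)\Phi$ lies in $\cV_0\oplus\cV_1$ by
(\ref{select}). Being antisymmetric, it lies in $\cV_1$, where $A=4\ell$ by
(\ref{E}). Let $Q_{ab}=[A_{ab},X_a]$, and let $P_{ab}$ denote $P_2$ acting on
copies $a$ and $b$. We obtain the first of the relations
\begin{equation}\label{Q}
Q_{ab}P_{ab}=2\ell\,(X_a-X_b)P_{ab},\qquad
P_{ab}Q_{ab}=-2\ell\,P_{ab}(X_a-X_b),\qquad Q_{ab}=-Q_{ba}.
\end{equation}
The second is its adjoint, and the third follows from
$[A_{ab},X_a+X_b]=0$.

Return to general $k$. Choose $\Psi\in\cV_j$, $\Psi'\in\cV_{j+1}$ and a
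Hermitian $X$ with $\xi=\bra{\Psi'}X_0\ket\Psi\ne0$, and abbreviate
$\{O\}=\bra{\Psi'}SO\ket\Psi$. Since $X_0$ preserves $\cH_k\otimes\cH$ and
$SX_1=X_0S$,
\begin{equation}
\{X_0\}=\tau_{j+1}\,\xi,\qquad\{X_1\}=\tau_j\,\xi .
\end{equation}
For $b\ge2$ we have $P_{1b}\Psi=\Psi$ and $P_{0b}S\Psi'=S\Psi'$, so
(\ref{Q}) gives
\begin{equation}
\{Q_{0b}+Q_{1b}\}=-2\ell\{X_0-X_b\}+2\ell\{X_1-X_b\}
=2\ell\,(\tau_j-\tau_{j+1})\,\xi .
\end{equation}
On the other hand $[H,X_0+X_1]=\sum_{b=2}^k(Q_{0b}+Q_{1b})$, because $Q_{01}$
and $Q_{10}$ cancel. Applying $\{\,\cdot\,\}$ to this identity and dividing
by $\xi$,
\begin{equation}
(E_{j+1}-E_j)(\tau_j+\tau_{j+1})=2\ell\,(k-1)(\tau_j-\tau_{j+1}).
\end{equation}
With (\ref{E}) this is a recursion for $\tau_j$, whose solution is
\begin{equation}\label{tau}
\tau_j=(-1)^j\prod_{i=0}^{j-1}\frac{1+i\kappa_0}{k+i\kappa_0},
\qquad0\le j\le R .
\end{equation}
Every factor in the product lies in $(0,1]$. The negative eigenvalues are
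therefore at least $\tau_1=-1/k$. The positive ones with $j\ge1$, if there
are any, are at most $\tau_2=(1+\kappa_0)/[k(k+\kappa_0)]\le\beta_k$. This is
the statement used in Section~\ref{sec:swap}.

It remains to verify the two properties. We write weights in the standard
orthonormal basis $\mathbf e_i$ and use Pieri's rules \cite{fh}.

\subsection{Bosons}

Here $\bs\lambda=q\mathbf e_1$ and $\cH_k=\vee^{kq}\mathbb{C}^N$. The
components of $\cH_k\otimes\cH$ have the two-row diagrams $((k+1)q-j,\,j)$,
$0\le j\le q$. Thus $R=q$ and all $\bs\gamma_i$ equal
$\mathbf e_1-\mathbf e_2$. Since
$\langle\bs\mu_j,\bs\gamma_{j+1}\rangle=(k+1)q-2j$ and
$\langle\bs\delta,\bs\gamma_{j+1}\rangle=1$, Eq.~(\ref{prop2}) holds with
$\ell=q$ and $\kappa_0=-1/q$.

\subsection{Fermions}

For $q$ fermions $\bs\lambda=\mathbf e_1+\dots+\mathbf e_q$, and $\cH_k$ has
the rectangular diagram $(k^q)$. The components of $\cH_k\otimes\cH$ have the
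diagrams $((k+1)^{q-j},k^j,1^j)$, $0\le j\le R=\min\{q,N-q\}$. Thus
$\bs\gamma_i=\mathbf e_{q+1-i}-\mathbf e_{q+i}$, and these roots are mutually
orthogonal. Since $\langle\bs\mu_j,\bs\gamma_{j+1}\rangle=k+1$ and
$\langle\bs\delta,\bs\gamma_{j+1}\rangle=2j+1$, we get $\ell=1$ and
$\kappa_0=1$.

For the even Fock space $\bs\lambda=\frac12(1,\dots,1)$ and
$\bs\delta=(N-1,\dots,1,0)$. The weights of $\cH$ are
$\frac12(\pm1,\dots,\pm1)$ with an even number of minus signs, and they form
one orbit of the Weyl group. For such a minuscule representation the highest
weights in $\cH_k\otimes\cH$ are the dominant sums of $k\bs\lambda$ and a
weight of $\cH$, each occurring once. Dominance requires the minus signs to
come last. Thus $R=\lfloor N/2\rfloor$ and
$\bs\gamma_i=\mathbf e_{N-2i+1}+\mathbf e_{N-2i+2}$, again mutually
orthogonal. Since $\langle\bs\mu_j,\bs\gamma_{j+1}\rangle=k+1$ and
$\langle\bs\delta,\bs\gamma_{j+1}\rangle=4j+1$, we get $\ell=1$ and
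$\kappa_0=2$.

For $k=2$, Eq.~(\ref{tau}) gives $\tau_2=1/3$ and $\tau_2=3/8$ in the two
fermionic cases. The numbers $\frac23(1-\tau_2)$ are then $4/9$ and $5/12$,
in agreement with the three-copy spectral gaps computed in \cite{iyer}.

\end{document}
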